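\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}
\newcommand{\E}{\mathbf{E}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\la}{\lambda}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\capa}{\operatorname{cap}}

\begin{document}

\title{Fluctuations of eigenvalues of matrix models\\ with arbitrary and critical potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that for every $\beta>0$ the variance of a linear eigenvalue statistic is bounded by a Sobolev norm of the test function, with a constant that depends neither on $n$ nor on the potential. The expectation differs from its equilibrium value by $O(\log n)$ for H\"older potentials, which is sharp for $\beta<2$, and by $O(1)$ for every real analytic potential. In the analytic case we find the correction to the expectation and the asymptotic law of the fluctuations. The support may have any number of intervals, and all types of critical points are allowed.
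\end{abstract}

\section{Introduction and main results}

The eigenvalues of an $n\times n$ real symmetric ($\beta=1$), Hermitian ($\beta=2$) or quaternion self-dual ($\beta=4$) matrix with weight $\exp\{-n\beta\operatorname{Tr}V(M)/2\}$ have the joint density
\begin{equation}\label{model}
Q_{n,\beta}^{-1}\,\Delta(\la)^\beta\prod_{i=1}^n e^{-n\beta V(\la_i)/2},\qquad \Delta(\la)=\prod_{i<j}|\la_i-\la_j|.
\end{equation}
We work with this density for all $\beta>0$. The potential $V$ is locally H\"older continuous, and $V(\la)\ge2(1+\epsilon)\log|\la|$ for large $|\la|$. The empirical measure converges to the equilibrium measure $\mu$, which has a compact support $\sigma$. Put
\[
U(z)=\int\log|z-\la|\,d\mu(\la),\qquad v=2U-V,\qquad v_*=\sup_\R v,\qquad \sigma_*=\{v=v_*\}.
\]
Then $U$ is continuous and $\sigma\subset\sigma_*$ (see \cite{ST}). We study the linear statistics $\N[f]=\sum_i f(\la_i)$ of real test functions.

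For general $V$ and smooth $f$, it was shown in \cite{BPS} that the variance of $\N[f]$ is $O(n\log n)$ and that the bias $\E\N[f]-n\int f d\mu$ is $O(\sqrt{n\log n})$. For $\beta=2$ the variance is bounded, by the Christoffel--Darboux formula. For other $\beta$, bounds of order one have required assumptions on $\mu$. Call $V$ \emph{regular} if $\sigma_*=\sigma$ and the density $\rho$ of $\mu$ vanishes on $\sigma$ only at the endpoints, like a square root. Kriecherbauer and Shcherbina \cite{KS}, extending Johansson \cite{Jo}, proved that if $V$ is analytic and regular and $\sigma$ is one interval, then the variance is bounded and the bias has an explicit limit. They point out two questions for $\beta\ne2$: whether the variance is bounded for general $V$, and whether the bias is bounded for general analytic $V$.

Much has been done since for regular $V$. There are expansions to all orders \cite{BG1}, results for several intervals \cite{Sh,BG2}, and results under weaker smoothness or on small scales \cite{LLW,BMP,Pe}. The preprint \cite{Zh} addresses test functions in $H^{1/2+\epsilon}$ for the Gaussian potential. Less is known in the critical cases. Bekerman, Lebl\'e and Serfaty \cite{BLS} allow zeros of $\rho$, with $\sigma_*=\sigma$. They prove the central limit theorem for test functions satisfying additional linear conditions at each zero, and ask what happens without these conditions. The case $\sigma_*\ne\sigma$ (birth of a cut) was studied for $\beta=2$ in \cite{Ey,Cl,Mo}. For general $\beta$, it was shown in \cite{FGSW} that eigenvalues stay away from a nondegenerate point of $\sigma_*\setminus\sigma$ if $\beta>1$, but not if $\beta<1$.

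We answer the questions of \cite{KS} and \cite{BLS}. The first result needs no potential at all.

\begin{theorem}\label{t1}
Let $\beta>0$, $n\ge1$, and let $\nu$ be a finite measure on $\R$ with $0<\int\Delta^\beta d\nu^{\otimes n}<\infty$. Let the eigenvalues have the law proportional to $\Delta^\beta d\nu^{\otimes n}$. Let $f$ be absolutely continuous with $f(-\infty)=f(+\infty)$, and for $\Im z>0$ put $\|f\|_z^2=(\Im z)^{-1}\int f'(\la)^2|\la-z|^2d\la$. Then
\[
\log\E e^{t(\N[f]-\E\N[f])}\le|t|\,\|f'\|_{L^1}+\frac{t^2}{\pi\beta}\|f\|_z^2,\qquad
\operatorname{Var}\N[f]\le6\Big(1+\frac1\beta\Big)\|f\|_z^2 .
\]
\end{theorem}

\begin{remark}
If $f$ is supported in an interval of length $d$, the variance is at most $6(1+\beta^{-1})d\,\|f'\|_{L^2}^2$. So the bound holds on all scales. After a Cayley transform, $\|f\|_z$ is a multiple of the $H^1$ seminorm on the circle. It cannot be replaced by an $H^s$ norm, $s<1$, with a constant bounded for large $\beta$. Indeed, for the uniform measure on the $2n$-th roots of unity and $f=\cos n\theta$, the variance tends to $n^2$ as $\beta\to\infty$.
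\end{remark}

For the finer results we make one assumption.

\medskip\noindent\textbf{Condition A.} \textit{$V$ is real analytic in a neighborhood of $\sigma_*$.}

\begin{theorem}\label{t2}
Let $\beta>0$, $n\ge2$ and $f\in H^1(\R)$.

(i) We have $|\E\N[f]-n\int fd\mu|\le C\|f\|_{H^1}\log n$, with $C=C(V,\beta)$.

(ii) Under Condition A, $|\E\N[f]-n\int fd\mu|\le C\|f\|_{H^1}$.

(iii) If $\beta<2$, there are $V\in C^\infty$ and $f\in C_0^\infty$ such that $\E\N[f]-n\int fd\mu\ge c\log n$ for large $n$.
\end{theorem}

Under Condition A, $\sigma$ is a union of disjoint intervals $\sigma_1,\dots,\sigma_q$, the set $\sigma_*\setminus\sigma$ is finite, and
\[
\rho(\la)=e^{\varphi(\la)}\prod_{s\in S_0}|\la-s|^{\gamma_s},\qquad\la\in\sigma .
\]
Here $\varphi$ is analytic and $S_0\subset\sigma$ is a finite set containing the endpoints. The exponents $\gamma_s>0$ are half-odd at the endpoints and even elsewhere (see \cite{DKM}). Let $\hat f$ be the harmonic extension of $f|_\sigma$ to $\overline{\mathbb C}\setminus\sigma$. Put $\kappa=1/\beta-1/2$ and
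\[
\langle f,h\rangle=\frac1{2\pi}\int_{\mathbb C}\nabla\hat f\cdot\nabla\hat h,\qquad
m(f)=\kappa\Big(\sum_{s\in S_0}\gamma_s\big(f(s)-\hat f(\infty)\big)-\langle f,\varphi\rangle\Big).
\]
Let $1_\alpha$ equal $1$ near $\sigma_\alpha$ and $0$ near the rest of $\sigma_*$. With $\mathcal A=(\langle1_\alpha,1_{\alpha'}\rangle)_{\alpha,\alpha'<q}$, define
\[
\Theta_n(f)=\sum_{k\in\Z^{q-1}}e^{-\frac\beta2(\mathcal A^{-1}(k-x),\,k-x)},\qquad
x_\alpha=n\mu(\sigma_\alpha)+m(1_\alpha)+\beta^{-1}\langle f,1_\alpha\rangle .
\]
If $q=1$, then $\Theta_n=1$. Finally, let $\mathcal E_V=\int(U-V)\,d\mu$.

\begin{theorem}\label{t3}
Assume Condition A and $\sigma_*=\sigma$. For every $\beta>0$ and every compactly supported $f\in H^1(\R)$,
\begin{align}
\E e^{\N[f]-n\int fd\mu}&=e^{m(f)+\langle f,f\rangle/2\beta}\,\frac{\Theta_n(f)}{\Theta_n(0)}+o(1),\label{lap}\\
\E\N[f]&=n\int fd\mu+m(f)+\frac d{dt}\log\Theta_n(tf)\Big|_{t=0}+o(1).\label{mean}
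\end{align}
Moreover,
\begin{equation}\label{ratio}
\frac{Q_{n+1,\beta}}{Q_{n,\beta}}\sim\frac{(\pi\beta n)^{\beta/2}}{\Gamma(1+\beta/2)}\,\frac{\Theta_{n+1}(0)}{\Theta_n(0)}\,
\exp\Big\{\frac\beta2(2n+1)\mathcal E_V-\beta\kappa\int\rho\log\rho\Big\}.
\end{equation}
\end{theorem}

\begin{remark}
If $\sigma$ is one interval, then $\N[f]-n\int fd\mu$ is asymptotically Gaussian with mean $m(f)$ and variance $\langle f,f\rangle/\beta$, whatever the zeros of $\rho$. A zero of order $\gamma_s$ contributes an atom $\kappa\gamma_s$ to $m$. For example, if $V=\la^4/4-\la^2$, then $\rho=\la^2\sqrt{4-\la^2}/2\pi$ and
\[
m(f)=\kappa\Big(\frac{f(2)+f(-2)}2+2f(0)-\frac3\pi\int_{-2}^2\frac{f(\la)\,d\la}{\sqrt{4-\la^2}}\Big).
\]
\end{remark}

The last theorem covers the remaining analytic potentials. For $s\in\sigma_*\setminus\sigma$, let $2\nu_s$ be the order of the zero of $v_*-v$ at $s$. Let $l_s$ be the number of eigenvalues in a small fixed neighborhood of $s$, and put $\xi_s=(\nu_s(2-\beta)-1)/\beta$.

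\begin{theorem}\label{t4}
Assume Condition A. If $\xi_s\notin\{0,1,2,\dots\}$, then $l_s=\max\{0,\lceil\xi_s\rceil\}$ with probability tending to one. Otherwise $l_s\in\{\xi_s,\xi_s+1\}$ with probability tending to one. The probability of each vector $l=(l_s)$ allowed by these rules is bounded below, and is given asymptotically by \eqref{Pl2}. Conditionally on such an $l$, \eqref{lap} and \eqref{mean} hold with $m(f)$ replaced by $m(f)+\sum_sl_s(f(s)-\hat f(s))$, both there and in $\Theta_n$.
\end{theorem}

We obtain no rate of convergence in Theorems \ref{t3} and \ref{t4}. In particular, the remainder $O(n^{-1})$ that \cite{KS} gives for analytic $f$ and regular one-interval potentials is not claimed for critical ones.

Theorem \ref{t1} comes from the discrete Pr\'ekopa--Leindler inequality of Klartag and Lehec \cite{KL,HKS}, applied to counting functions. That inequality was applied to the positions of particles in discrete ensembles in \cite{BKM}, to prove log-concavity. We then use the perturbed loop equation of \cite{Jo,KS}, down to the microscopic scale as in \cite{BMP}. This determines the mean logarithmic potential up to one constant on each interval where $\rho>0$. We match these constants by computing the cost of adding an eigenvalue at different points of $\sigma$.

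Theorem \ref{t1} is proved in Section \ref{s2}, and Theorem \ref{t2}(i),(ii) in Section \ref{s3}. Section \ref{s4} proves Theorems \ref{t3}, \ref{t4} and \ref{t2}(iii). An a priori bound and a comparison of local statistics are deferred to Sections \ref{s5} and \ref{s6}.

\section{Proof of Theorem \ref{t1}}\label{s2}

We use the following result (\cite[Theorem 1.4]{KL} for $M=1$, \cite[Theorem 1.2]{HKS} in general). If $F_1,\dots,F_4:\Z^M\to[0,\infty)$ satisfy
\[
F_1(x)F_2(y)\le F_3\Big(\Big\lfloor\frac{x+y}2\Big\rfloor\Big)F_4\Big(\Big\lceil\frac{x+y}2\Big\rceil\Big)\quad\text{for all }x,y,
\]
with rounding in each coordinate, then $\sum F_1\sum F_2\le\sum F_3\sum F_4$.

\begin{lemma}\label{l1}
Let $k\in L^1(\R^2)$ and $f'(s)=\int(k(s,t)-k(t,s))\,dt$. Then for all $n$ and $\nu$,
\[
\log\big(\E e^{\N[f]}\,\E e^{-\N[f]}\big)\le\iint\Big(|k(s,t)|+\frac2\beta(s-t)^2k(s,t)^2\Big)ds\,dt .
\]
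\end{lemma}

\noindent\textbf{Proof.} Since $f$ is bounded and continuous, truncation and weak approximation reduce the claim to a measure $\nu$ with $M<\infty$ atoms. A configuration $X$ is then a set of $n$ atoms. We encode it by the values at the atoms of its counting function $N_X(t)=\#\{\la\in X:\la\le t\}$, a point of $\Z^M$.

Given $X,X'$, the functions $\lceil(N_X+N_{X'})/2\rceil$ and $\lfloor(N_X+N_{X'})/2\rfloor$ are the counting functions of two configurations $X_+,X_-$. These have the same union and intersection as $X,X'$, so the product of the weights of the atoms is unchanged. Put $H=N_X-N_{X'}$ and $H_*=N_{X_+}-N_{X_-}$. Then $H_*\in\{0,1\}$ and $H_*\equiv H\pmod 2$. Let $x_1<\dots<x_{2r}$ be the points of the symmetric difference, and let $\epsilon_i,\epsilon_i^*=\pm1$ be the jumps of $H,H_*$ at $x_i$. Then
\[
\mathcal G:=\log\frac{\Delta(X_+)\Delta(X_-)}{\Delta(X)\Delta(X')}=\frac12\sum_{i<j}(\epsilon_i^*\epsilon_j^*-\epsilon_i\epsilon_j)\log(x_j-x_i).
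\]
For $s<t$ we have $(H(t)-H(s))^2=\sum_{i,j}\epsilon_i\epsilon_j\mathbf 1\{x_i,x_j\in(s,t]\}$, and likewise for $H_*$. The diagonal terms agree, and $\sum_{i<j}\epsilon_i\epsilon_j=\sum_{i<j}\epsilon_i^*\epsilon_j^*=-r$. The integral of $(t-s)^{-2}$ over $-A<s<x_i$, $x_j<t<A$ equals $-\log(x_j-x_i)+\log(A/2)+o(1)$ as $A\to\infty$. Hence
\[
\mathcal G=\frac18\iint\frac{(H(s)-H(t))^2-(H_*(s)-H_*(t))^2}{(s-t)^2}
\ge\frac18\iint\frac{(|H(s)-H(t)|-1)_+^2}{(s-t)^2}.
\]
On the other hand,
\[
\sum_Xf-\sum_{X'}f=-\int f'H=-\iint(H(s)-H(t))\,k(s,t)\,ds\,dt .
\]
Maximizing pointwise over $|H(s)-H(t)|$, we see that $\sum_Xf-\sum_{X'}f-\beta\mathcal G$ is at most the right side of the lemma. Call that quantity $A$. Now take for $F_1,F_2,F_3,F_4$ the unnormalized weight of a configuration multiplied by $e^{\N[f]}$, $e^{-\N[f]}$, $e^A$, $1$ respectively. Set them to zero at the points of $\Z^M$ that encode no configuration. $\square$

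\medskip\noindent\textbf{Proof of Theorem \ref{t1}.} Take $k(s,t)=f'(s)P(t)$, where $P(t)=\Im z/(\pi|t-z|^2)$. Since $\int(s-t)^2P(t)^2dt=|s-z|^2/(2\pi\Im z)$, Lemma \ref{l1} gives
\[
\E e^{t\N[f]}\,\E e^{-t\N[f]}\le e^{|t|a+t^2b^2},\qquad a=\|f'\|_{L^1},\quad b^2=\|f\|_z^2/\pi\beta .
\]
After centering, each factor is at least $1$ by Jensen's inequality. This proves the first bound. The product is also at least $1+t^2\operatorname{Var}\N[f]$. Take $t=1/(a+b)$ and use $a\le\sqrt\pi\|f\|_z$. We get
\[
\operatorname{Var}\N[f]\le(e-1)(a+b)^2\le(e-1)(\pi+\pi^{-1})(1+\beta^{-1})\|f\|_z^2 .\qquad\square
\]

We record some consequences. Fix a finite union $I$ of nondegenerate compact intervals. Let $\Lambda(f)$ be the supremum of $\log(\E e^{\N[f]}\E e^{-\N[f]})$ over all $n$ and all $\nu$ supported in $I$. This functional is convex and even, and it bounds the logarithm of $\E e^{\N[f]-\E\N[f]}$. For any other law $\tilde\PP$, the entropy inequality gives
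\begin{equation}\label{ent}
|\tilde\E\N[f]-\E\N[f]|\le\log\E(d\tilde\PP/d\PP)^2+\Lambda(f).
\end{equation}
If $d\tilde\PP/d\PP$ is proportional to $e^{\N[h]}$, the first term on the right is at most $\Lambda(2h)$. Put
\[
h_z(\la)=\beta\log|z-\la|,\qquad G(z)=\sum_i(z-\la_i)^{-1}.
\]

\begin{lemma}\label{l2}
Let $z=c+i\eta$, with $c$ in a bounded set and $0<\eta\le1$, and fix $t\in\R$.

(a) $\Lambda(f)\le C(\|f\|_{H^1}+\|f\|_{H^1}^2)$, $\ \Lambda(\eta^2|z-\cdot|^{-2})\le C$, and $\E|G(z)-\E G(z)|^2\le C\eta^{-2}$.

(b) $\Lambda(t(h_z-h_{c+i\eta'}))\le C\log(\eta'/\eta)$ for $\eta'\ge\eta$, and $\Lambda(th_z)\le C\log(2/\eta)$.

(c) $\Lambda(t(h_z-h_w))\le C$ if $|w-z|\le2\eta$ and $\Im w\ge\eta/2$.

(d) Let $T\ge2$, and let $\chi_i$ be the uniform probability density on $[c+T^{-i},c+2T^{-i}]$. If $f'=\chi_j-\chi_0$, then $\Lambda(f/T)\le Cj/T$, with $C=C(\beta)$.
\end{lemma}

\noindent\textbf{Proof.} Parts (a) and (c) follow from the proof of Theorem \ref{t1}. For the first bound in (a), cut off $f$ outside $I$. In (c), the derivative is $O(\eta|\la-z|^{-2})$.

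In (b), the function $f=t(h_z-h_{c+i\eta'})$ has a derivative which is odd about $c$, with $|(s-c)f'(s)|\le C$ and $\|f'\|_{L^1}\le C\log(\eta'/\eta)$. Apply Lemma \ref{l1} with $k(s,s')=f'(s)\mathbf 1\{|s'-c|\le|s-c|\}/(2|s-c|)$. The second bound follows by convexity, taking $\eta'=1$.

In (d), take $k(s,s')=T^{-1}\sum_{i=1}^j\chi_i(s)\chi_{i-1}(s')$. The terms have disjoint supports, so $\iint|k|=j/T$ and $\iint(s-s')^2k^2\le4j/T$. $\square$

\section{Proof of Theorem \ref{t2}}\label{s3}

Let $I$ contain $\sigma_*$ in its interior. For a continuous $h$, denote by $\PP_h,\E_h$ the law with $d\nu=\mathbf 1_Ie^{-n\beta V/2+h}d\la$, and by $p$ its first marginal density. Put
\[
b(f)=\E_h\N[f]-n\int fd\mu,\qquad W(z)=b(\log|z-\cdot|),\qquad u(z)=b\big((z-\cdot)^{-1}\big)=2\partial_zW .
\]
The following a priori bounds are proved in Section \ref{s5}.

\begin{proposition}\label{p1}
If $|h|\le A\log n$ on $I$, then, with $C=C(V,\beta,I,A)$,
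\begin{equation}\label{apriori}
|W|\le C\log n\ \text{ on }\mathbb C,\qquad p\le n^Ce^{-n\beta(v_*-v)/2}\ \text{ on }I .
\end{equation}
The conditional density of one eigenvalue given the others is at most $n^C$.
\end{proposition}

Under \eqref{model}, all eigenvalues lie in a large fixed interval with probability $1-O(e^{-cn})$ \cite[Lemma 4.4]{Jo}. By \eqref{apriori} for that interval, the same is true for every $I$. Hence it suffices to prove our results for $\PP_0$, with $I$ a closed neighborhood of $\sigma_*$ as small as we like. For exponential moments this reduction uses the Schwarz inequality and Theorem \ref{t1}.

\medskip\noindent\textbf{Proof of (i).} Let $|\partial|$ be the Fourier multiplier $|k|$. Since $b(1)=0$,
\begin{equation}\label{bias}
b(f)=-\frac1\pi\int_\R W\,|\partial|f\,d\la .
\end{equation}
The function $W$ is harmonic off $I$ and vanishes at infinity. So \eqref{apriori} gives $\|W\|_{L^2(\R)}\le C\log n$, and (i) follows. $\square$

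\medskip\noindent\textbf{Proof of (ii).} We show that $\|W\|_{L^2(\R)}\le C$. Put
\[
g(z)=\int\frac{d\mu(\la)}{z-\la},\qquad g_n=g+\frac un,\qquad y=2g-V',\qquad V(z,\la)=\frac{V'(z)-V'(\la)}{z-\la}.
\]
The equilibrium equation $g^2-V'g+\int V(z,\la)d\mu(\la)=0$ shows that $y^2$ is analytic in a complex neighborhood $\mathbf D$ of $I$. We have $y(\la+i0)=-2\pi i\rho(\la)$ on $\sigma$, and $y=v'$ on $I\setminus\sigma$. Shrinking $I$ and $\mathbf D$, we may assume that each component of $I$ contains one component of $\sigma_*$, and that the zero set of $y^2$ is $S=S_0\cup(\sigma_*\setminus\sigma)$. Then $\rho$ on $\sigma$, and $v_*-v$ on $I\setminus\sigma$, are bounded below by $c\dist(\cdot,S)^C$. Denote by $B_j$ the components of $\sigma\setminus S$.

\medskip\noindent\emph{Step 1. The loop equation.} Let $h$ be smooth, with $|h|\le A\log n$. Integrating by parts against $(w-\la)^{-1}$ and subtracting the equilibrium equation, we get for $w\in\mathbf D$, $\Im w>0$,
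\begin{equation}\label{loop}
yu=\kappa y'+a-\frac2\beta\int\frac{h'(\la)p(\la)}{w-\la}d\la+\frac{2\kappa u'-u^2-\E_h(G-\E_hG)^2}n+O\Big(\frac{e^{-cn}}{\Im w}\Big).
\end{equation}
The last term comes from the endpoints of $I$, by \eqref{apriori}. The function
\[
a(w)=\kappa V''(w)-b(V(w,\cdot))
\]
is analytic in $\mathbf D$, real on $\R$, and $O(\log n)$ by \eqref{apriori} and \eqref{bias}. Fix a function $h_0$ which is constant on each component of $I$.

\begin{lemma}\label{l3}
There are $\delta,\epsilon_0,R_0>0$ such that the following holds for large $n$. Let $c\in\sigma$, $d=\dist(c,S)\ge n^{-\delta}$, $r=\rho(c)$, and $z=c+i\eta$ with $R_0/(nr)\le\eta\le\epsilon_0d$. Let $h=h_0+th_z$ with $t\in\{0,1\}$. Then $|\Im g_n(z)|\le C(r+\eta)$, and
\begin{equation}\label{local}
y(z)u(z)=\kappa y'(z)+a(z)-t\Big(g'(z)+\frac{\Im g(z)}\eta\Big)+O\Big(\frac1{n\eta^2}+n^{-1/2}\Big).
\end{equation}
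\end{lemma}

\noindent\textbf{Proof.} Choose $\delta$ so that $r,d\ge n^{-1/20}$. For $|w-c|\le2\epsilon_0d$ we have $|y(w)|\asymp r$ and $|y'(w)|\le Cr/d$. Let $M(\eta)=n^{-1}\max_{|w-z|\le\eta/2}|u(w)|$, which is a continuous function of $\eta$. In this disc, $|\Im g|\le C(r+\eta)$ and $|\Im g_n|\le C(r+\eta)+M$.

We have $\int p\,|w-\la|^{-2}d\la=|\Im g_n(w)|/\Im w$, and similarly for $g$. So $u'/n$ and, by the Schwarz inequality, the integral in \eqref{loop} are $O((r+\eta+M)/\eta)$. With Lemma \ref{l2}(a) and $x=1/(nr\eta)\le1/R_0$, equation \eqref{loop} gives
\[
\frac Mr\le C\Big(\frac{\log n}{nr^2}+x+x^2+x\frac Mr+\frac{M^2}{r^2}\Big).
\]
At $\eta=\epsilon_0d$ we have $M/r=o(1)$, because $|u(w)|\le C\log n/\Im w$ by \eqref{apriori}. If $R_0$ is large, continuity in $\eta$ yields $M/r\le C(x+\log n/(nr^2))$ on the whole range. This proves the first claim.

It also gives $|u|\le C(\eta^{-1}+r^{-1}\log n)$ in the disc, and Cauchy's formula bounds $u'(z)$. At $w=z$, the term of \eqref{loop} containing $h'$ equals $-t(g_n'(z)+\Im g_n(z)/\eta)$. Substituting the bounds for $u$ and $u'$ gives \eqref{local}. $\square$

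\medskip
We draw two conclusions. First let $t=0$ and $\eta_0=n^{-1/4}$. By \eqref{local}, $2\partial_z(W-\kappa\log|y|)$ equals $a/y$ up to the error term divided by $y$. The function $a/y$ continues analytically across $B_j$, is purely imaginary there, and is $O(r^{-1}\log n)$. Hence $\Re(a/y)(c+i\eta_0)=O(\eta_0\log n/(rd))=o(1)$. Integrate horizontally at height $\eta_0$, and then vertically. We obtain constants $\theta_j=\theta_j(n,h_0)=O(\log n)$ such that, under $\PP_{h_0}$,
\begin{equation}\label{Wj}
W(c+i\eta)=\theta_j+\kappa\log\rho(c)+O\Big(\frac1{n\rho(c)\eta}\Big)+o(1).
\end{equation}
This holds uniformly for $c\in B_j$, $\dist(c,S)\ge n^{-\delta}$ and $R_0/(n\rho(c))\le\eta\le\eta_0$.

Second, let $c$ lie in a fixed compact interval $B\subset B_j$, and put
\[
F(z)=\log\E_{h_0}e^{\N[h_z]}-\E_{h_0}\N[h_z].
\]
Then $\partial_\eta F=-\beta\Im(u_{t=1}-u_{t=0})(z)$. By \eqref{ent} and Lemma \ref{l2}(b), the values of $a(z)$ for $t=0$ and $t=1$ differ by $O(\log(2/\eta))$. Also $-\Im g/(\eta y)=i/(2\eta)+O(1)$. Subtract the two equations \eqref{local} and integrate up to $z_1=c+i\eta_1$, with $\eta_1$ small and fixed. For $R_0/(n\rho(c))\le\eta\le\eta_1$ this gives
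\begin{equation}\label{Fz}
F(z)+\frac\beta2\log\eta=F(z_1)+\frac\beta2\log\eta_1+O\Big(\eta_1\log\frac2{\eta_1}+\frac1{n\eta}\Big).
\end{equation}
Since $0\le F(z_1)\le\Lambda(h_{z_1})$, the left side is $O(1)$.

\medskip\noindent\emph{Step 2. Adding an eigenvalue.} Fix $R\ge R_0$. For $c\in B$ let $\eta=\eta(c)=R/(n\rho(c))$ and $z=c+i\eta$. Let $Z_n,Z_{n+1}$ be the partition functions of $n$ and $n+1$ eigenvalues with the same weight $\mathbf 1_Ie^{-n\beta V/2+h_0}$. For the larger system, let $p^+$ be the first marginal density and $\E^c$ the expectation given $\la_{n+1}=c$. Put
\[
Y=\prod_{i\le n}\frac{|z-\la_i|^\beta}{|c-\la_i|^\beta}\ge1,\qquad\K(c)=p^+(c)\,\E^cY,\qquad \PP_{(c)}=\PP_{h_0+h_z}.
\]
Directly from the definitions, for every event $\mathcal B$,
\begin{equation}\label{palm}
p^+(c)\,\E^c\{Y\mathbf 1_{\mathcal B}\}=\K(c)\,\PP_{(c)}(\mathcal B),\qquad
\K(c)=\frac{Z_n}{Z_{n+1}}\,e^{-n\beta V(c)/2+h_0(c)}\,\E_{h_0}e^{\N[h_z]}.
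\end{equation}
We have $nU(z)-nV(c)/2=nv_*/2+\pi R+o(1)$ and $\beta\kappa=1-\beta/2$. Therefore
\begin{align}
\log\frac{\K(c)}{\rho(c)}&=\log\frac{Z_n}{Z_{n+1}}+\frac{n\beta v_*}2+\frac\beta2\log\frac nR+\pi\beta R+A_n(c)+o(1),\label{Kc}\\
A_n(c)&=h_0(c)+\beta W(z)+F(z)+\frac\beta2\log\eta-\beta\kappa\log\rho(c).\notag
\end{align}
By \eqref{Wj} and \eqref{Fz}, $A_n(c)=\beta\theta_j+O(1)$. Let $Y_J$ be the part of the product $Y$ which involves the $J$ nearest eigenvalues on each side of $c$.

\begin{lemma}\label{l4}
For every $\epsilon>0$, all sufficiently large $J,M$ and all large $n$,
\[
\int_Bp^+\,\E^c\min\{Y_J,M\}\,dc\le\int_B\K\,dc\le(1+\epsilon)\int_Bp^+\,\E^c\min\{Y_J,M\}\,dc .
\]
\end{lemma}

\noindent\textbf{Proof.} The first inequality is obvious. By \eqref{Kc}, the ratio of any two values of $\K$ on $B$ is bounded. In view of \eqref{palm}, it suffices to make $\PP_{(c)}(Y>M)$ and $\PP_{(c)}(Y>e^{\epsilon/4}Y_J)$ small on average over $c\in B$. Constants in this proof may depend on $R$.

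Let $z_0=c_0+i\eta(c_0)$, and average over the window $|c-c_0|\le\eta(c_0)$. For every real $\la$, an elementary estimate gives
\begin{equation}\label{window}
\Big(\frac1{\eta(c_0)}\int_{|c-c_0|\le\eta(c_0)}\log^2\Big(1+\frac{\eta(c)^2}{(c-\la)^2}\Big)dc\Big)^{1/2}\le\frac{C\eta(c_0)^2}{|z_0-\la|^2}.
\end{equation}
So the window average of $\E_{(c_0)}\log Y$ is at most $Cn\eta(c_0)|\Im g_n(z_0)|\le C$, by Lemma \ref{l3}. By Lemma \ref{l2}(c) and the Schwarz inequality, $\PP_{(c)}(\mathcal B)\le C\PP_{(c_0)}(\mathcal B)^{1/2}$. Hence the average of $\PP_{(c)}(Y>M)$ is $O((\log M)^{-1/2})$.

Next fix $A\ge1$. Apply Lemma \ref{l3} with $t=1$ at $c+iA\eta$, and change the measure to $\PP_{(c)}$ by \eqref{ent} and Lemma \ref{l2}(a),(b). For large $n$ we get
\[
\E_{(c)}\sum_i\frac{A^2\eta^2}{(c-\la_i)^2+A^2\eta^2}\le CA .
\]
Thus the eigenvalues with $|\la_i-c|>A\eta$ contribute $O(1/A)$ to the mean of $\log Y$, and the mean number of the other eigenvalues is $O(A)$. Choose $A$ large, then $J$ large, and use Markov's inequality. $\square$

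\medskip
The larger system is a model of size $n+1$ with $h=h_0+\beta V/2$, so $\int_Bp^+\to\mu(B)$. Lemma \ref{l4} therefore gives $\int_B\K\asymp1$. This is true for intervals $B$ in every $B_j$. By \eqref{Kc}, there is $\theta=O(\log n)$ such that $\theta_j=\theta+O(1)$ for all $j$.

\medskip\noindent\emph{Step 3. The maximum principle.} Let $h=h_0=0$. Let $\Omega$ be the complement in $\overline{\mathbb C}$ of
\[
\{c+i\eta:\ c\in\sigma,\ |\eta|\le\eta_0\}\cup\{z:\dist(z,S)\le2n^{-\delta}\}.
\]
If $\delta$ is small enough, \eqref{apriori} gives $p\le e^{-\sqrt n}$ on $I\cap\Omega$. So $W$ differs by a uniform $o(1)$ from a function harmonic in $\Omega$. The function
\[
\Phi(z)=C_1+\sum_{s\in S}\big(U(z)-\log|z-s|\big)
\]
is harmonic in $\Omega$, including at infinity. For large $C_1$ it exceeds $1+\log_+(1/\dist(z,S))$.

We have $|W-\theta|\le C\Phi$ on $\partial\Omega$. On the horizontal parts this follows from \eqref{Wj}, and on the circular parts from \eqref{apriori}. The bound thus holds in $\Omega$. Since $W(\infty)=0$, we get $\theta=O(1)$, and then $\|W\|_{L^2(\R\cap\Omega)}\le C$. The $2n^{-\delta}$-neighborhood of $S$ contributes $o(1)$ to the norm, by \eqref{apriori}.

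For the remaining points $c\in\sigma$, take $\eta(c)=R_0/(n\rho(c))$. Then $|W(c+i\eta(c))|\le C\Phi(c)$ by \eqref{Wj}, and
\[
W(c+i\eta(c))-W(c)=\frac n2\int\log\Big(1+\frac{\eta(c)^2}{(c-\la)^2}\Big)(p-\rho)(\la)\,d\la .
\]
By \eqref{window}, Minkowski's inequality and Lemma \ref{l3}, the quadratic mean of this difference over each window is at most $Cn\eta(c_0)\rho(c_0)\le C$. So $\|W\|_{L^2(\R)}\le C$, and \eqref{bias} proves (ii). $\square$

\section{Proof of Theorems \ref{t3}, \ref{t4}}\label{s4}

The bounds of Section \ref{s3} become exact in the limit because of the following lemma, proved in Section \ref{s6}.

\begin{lemma}\label{l5}
For fixed $R,J,M$, the quantity $\mu(B)^{-1}\int_Bp^+\,\E^c\min\{Y_J,M\}\,dc$ changes only by $o(1)$ when $B$, $h_0$ or the potential $V$ satisfying Condition A is changed.
\end{lemma}

We also need some identities. Let $\ell$ be the harmonic extension of $\log\rho$, and let $\mathsf g(w,z)$ be the Green function of $\overline{\mathbb C}\setminus\sigma$. The harmonic extension of $\log|z-\cdot|$ is $\log|z-w|+\mathsf g(w,z)-\mathsf g(w,\infty)$. By Green's formula,
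\begin{equation}\label{id1}
\langle h_z,f\rangle=\beta\big(\hat f(\infty)-\hat f(z)\big),\qquad m(h_z)=\beta\kappa\big(\ell(z)-\ell(\infty)\big).
\end{equation}
Near $B$, the function $\mathsf g$ is asymptotic to the Green function of the half-plane. So, uniformly in $c\in B$,
\begin{equation}\label{id2}
\langle h_z,h_z\rangle=\beta^2\log\frac{\capa\sigma}{2\eta}+o(1),\qquad z=c+i\eta,\quad\eta\to0 .
\end{equation}
On $\sigma$ we have $V/2=U-v_*/2$. Letting $z$ approach $\sigma$ in \eqref{id1} and integrating against $\mu$, we get
\begin{equation}\label{id3}
\begin{gathered}
\langle V/2,f\rangle=\hat f(\infty)-\int fd\mu,\qquad\langle V/2,V/2\rangle=\log\capa\sigma-\int Ud\mu,\\
m(V/2)=\kappa\Big(\int\rho\log\rho-\ell(\infty)\Big).
\end{gathered}
\end{equation}

\noindent\textbf{Proof of Theorem \ref{t3}.} Put
\[
L_n(f)=\log\E_0e^{\N[f]-n\int fd\mu},\qquad L^G(f)=m(f)+\langle f,f\rangle/2\beta .
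\]
By Theorem \ref{t2}(ii) and Lemma \ref{l2}(a), the convex functionals $L_n$ are uniformly bounded on bounded subsets of $H^1(I)$. Hence they are equicontinuous. It suffices to work along a subsequence on which $L_n\to L$ uniformly on compact sets, and on which the numbers $n\mu(\sigma_\alpha)$ converge modulo $1$. Write $\Theta=\lim\Theta_n$.

Convergence of Laplace transforms implies convergence of their derivatives. So the bias under $\PP_h$ converges to $b_h(f)=\frac d{dt}L(h+tf)|_{t=0}$. This is a continuous functional on $H^1(I)$, supported on $\sigma$ by \eqref{apriori}. It is determined by its potential $W^h(z)=b_h(\log|z-\cdot|)$, and \eqref{bias} remains valid with $W^h\in L^2(\R)$.

\medskip\noindent\emph{Step 1. The limiting equation.} Let $h$ be real analytic near $I$. The integral $\int h'(\la)(z-\la)^{-1}d\mu$ equals $h'(z)y(z)/2$ plus a real analytic function. So \eqref{loop} gives, in the limit,
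\[
u=2\partial_zW^h=\kappa\,\frac{y'}y-\frac{h'}\beta+\frac{a_h}y,
\]
where $a_h$ is analytic in $\mathbf D$ and real on $\R$. By \eqref{bias}, $b_h(f)$ is the integral of $f'$ against an $L^2$ function. Hence $u(s+i\eta)=o(\eta^{-3/2})$ for $s\in S$.

It follows that $a_h/y$ is $O(|z-s|^{-1/2})$ at an endpoint $s$, and has at most a simple pole at an interior zero $s$. Since $a_h/y$ is purely imaginary on $\sigma$, the real part of its primitive is bounded, and is constant on each $B_j$. By uniqueness in the Dirichlet problem,
\begin{equation}\label{Wh}
W^h=\kappa\ell-\hat h/\beta+\hat\theta^h,
\end{equation}
where the function $\theta^h$ on $\sigma$ is constant on each $B_j$.

\medskip\noindent\emph{Step 2. Dependence on $h$.} Let $\vartheta$ be the jump of $\theta^h-\theta^0$ at an interior zero $s$. Take $f$ from Lemma \ref{l2}(d) with $c=s$. The function $|\partial|f$ is the Hilbert transform of $\chi_j-\chi_0$. So \eqref{bias} and \eqref{Wh} give, as $j\to\infty$,
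\[
|(b_h-b_0)(f)|=\pi^{-2}|\vartheta|\,j\log T+O(1).
\]
But by \eqref{ent}, applied to $f/T$, this is at most $T\Lambda(2h)+Cj$. Letting $j\to\infty$ and then $T\to\infty$, we find $\vartheta=0$.

Let $\mathcal L$ be the span of $1_1,\dots,1_q$. We have shown that $\theta^h-\theta^0\in\mathcal L$. By \eqref{id1} and \eqref{Wh}, $b_h-b_0=\langle h/\beta-\theta^h+\theta^0,\cdot\rangle$. Write $f=f^\circ+\bar f$, where $\bar f\in\mathcal L$ vanishes on $\sigma_q$ and $\langle f^\circ,1_\alpha\rangle=0$ for all $\alpha$. Integrating $b_{\bar f+tf^\circ}(f^\circ)$ over $0\le t\le1$ yields
\begin{equation}\label{split}
L(f)=L(\bar f)+b_0(f^\circ)+\langle f^\circ,f^\circ\rangle/2\beta .
\end{equation}
This holds for analytic $f$, and by continuity for all $f\in H^1(I)$.

\medskip\noindent\emph{Step 3. Matching.} Take $h_0=h\in\mathcal L$ and $B\subset B_j\subset\sigma_\alpha$ in \eqref{Kc}. By Theorem \ref{t2}(ii) and \eqref{ent}, we now have $a=O(1)$ under $\PP_h$. So \eqref{local} with $t=0$ gives $W(z)=W(z_1)+O(\eta_1+R^{-1})$. Together with \eqref{Fz}, this gives
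\begin{multline*}
A_n(c)=h(c)-\beta\kappa\log\rho(c)+L(h+h_{z_1})-L(h)+\frac\beta2\log\eta_1\\
+O\Big(\eta_1\log\frac2{\eta_1}+\frac1R\Big)+o(1).
\end{multline*}
Let $\eta_1\to0$. By \eqref{id1}, $\bar h_{z_1}$ tends to a function $\tau_\alpha\in\mathcal L$ such that
\begin{equation}\label{tau}
\langle\tau_\alpha,f\rangle=\beta\big(\hat f(\infty)-f|_{\sigma_\alpha}\big),\qquad f\in\mathcal L .
\end{equation}
Now apply \eqref{split} and \eqref{id2}, and use $b_0(h_{z_1})=\beta W^0(z_1)$ together with \eqref{Wh}. We obtain $A_n(c)=A_j+O(1/R)+o(1)$, where
\[
A_j=h|_{\sigma_\alpha}+\beta\theta^0|_{B_j}-b_0(\tau_\alpha)-\frac{\langle\tau_\alpha,\tau_\alpha\rangle}{2\beta}+L(h+\tau_\alpha)-L(h)+\frac\beta2\log\frac{\capa\sigma}2 .
\]
By Lemmas \ref{l4} and \ref{l5}, the ratio of the values of $\mu(B)^{-1}\int_B\K$ for any two intervals $B$ tends to $1$. Letting $R\to\infty$ in \eqref{Kc}, we conclude that $A_j=A$ does not depend on $j$.

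Comparing two intervals $B_j$ in the same $\sigma_\alpha$ shows that $\theta^0\in\mathcal L$. Hence $b_0=m-\langle\theta^0,\cdot\rangle$ by \eqref{id1} and \eqref{Wh}. In particular $b_0(f^\circ)=m(f^\circ)$. Put $\Psi=L-L^G$. Then \eqref{split} reads $\Psi(f)=\Psi(\bar f)$. Using \eqref{tau} and $\hat\theta^0(\infty)=-\kappa\ell(\infty)$, we can rewrite $A$ as
\begin{equation}\label{A}
A=\Psi(h+\tau_\alpha)-\Psi(h)+\hat h(\infty)-\beta\kappa\ell(\infty)+\frac\beta2\log\frac{\capa\sigma}2 .
\end{equation}
Since this does not depend on $\alpha$, the function $\Psi$ on $\mathcal L$ has the periods $\tau_q-\tau_\alpha$.

\medskip\noindent\emph{Step 4. The numbers of eigenvalues near each $\sigma_\alpha$.} Identify $h=\sum_{\alpha<q}t_\alpha1_\alpha$ with $t\in\R^{q-1}$. Then $e^{L(h)}=\sum_x\Pi(x)e^{t\cdot x}$, where $\Pi$ is the limit law of $(\N[1_\alpha]-n\mu(\sigma_\alpha))_{\alpha<q}$. This law is supported on a translate of $\Z^{q-1}$. Similarly, $e^{L^G(h)}=\int\Pi^G(x)e^{t\cdot x}dx$ with a Gaussian density $\Pi^G$.

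For $\tau=\tau_q-\tau_\alpha$, \eqref{tau} gives $L^G(h+\tau)=L^G(h)+L^G(\tau)+t_\alpha$. By periodicity of $\Psi$, also $L(h+\tau)=L(h)+L^G(\tau)+t_\alpha$. By uniqueness for Laplace transforms,
\[
\Pi(x)\,e^{\tau\cdot x}=e^{L^G(\tau)}\,\Pi(x-e_\alpha),
\]
where $e_\alpha$ is the coordinate vector, and $\Pi^G$ satisfies the same equation. So $\Pi/\Pi^G$ is constant on the lattice. This means that $e^{\Psi(h)}=\Theta(h)/\Theta(0)$. Since $\Psi(f)=\Psi(\bar f)$ and $\Theta(f)=\Theta(\bar f)$, we get \eqref{lap}. Differentiation gives \eqref{mean}.

\medskip\noindent\emph{Step 5. The partition function.} Take $h=0$. Lemma \ref{l5} also compares different potentials. So, by \eqref{Kc}, the quantity $\log(Z_{n+1}/Z_n)-n\beta v_*/2-A$ is the same, up to $o(1)$, for $V$ and for $\la^2/2$. For the latter, $v_*=-1$, $\capa\sigma=1$ and $\ell(\infty)=-\log2\pi$. Selberg's integral gives in that case $Z_{n+1}/Z_n\sim2\pi(n\beta/2)^{\beta/2}e^{-n\beta/2}/\Gamma(1+\beta/2)$. Hence, by \eqref{A},
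\[
\frac{Z_{n+1}}{Z_n}\sim\frac{(\pi\beta n\capa\sigma)^{\beta/2}}{\Gamma(1+\beta/2)}\,e^{n\beta v_*/2-\beta\kappa\ell(\infty)}\,\frac{\Theta_n(\tau_\alpha)}{\Theta_n(0)} .
\]
Finally, $Z_n\sim Q_{n,\beta}$ and
\[
Z_{n+1}\sim Q_{n+1,\beta}\exp\Big\{(n+1)\frac\beta2\int Vd\mu+L_{n+1}(\beta V/2)\Big\}.
\]
Evaluate the last term by \eqref{lap} and \eqref{id3}. By \eqref{id3} and \eqref{tau}, $\Theta_{n+1}(\beta V/2)=\Theta_n(\tau_\alpha)$. Since $v_*=\int(2U-V)d\mu$, we arrive at \eqref{ratio}. $\square$

\medskip\noindent\textbf{Proof of Theorem \ref{t4}.} Write $I=I'\cup\bigcup_sI_s$, where $I'$ is a neighborhood of $\sigma$ and $I_s$ is a neighborhood of $s\in\sigma_*\setminus\sigma$. Theorem \ref{t3} applies to the model restricted to $I'$, since we may raise $V$ away from $I'$. Let $Q'_N$ and $L'_N$ refer to that model with $N$ eigenvalues. Fix $l$, and put $|l|=\sum l_s$ and $N=n-|l|$.

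Given the eigenvalues $x=(x_1,\dots,x_{|l|})$ outside $I'$, the others form the model of size $N$ on $I'$, perturbed by $h^x=\beta\sum_i\log|x_i-\cdot|-\beta|l|V/2$. Hence, with $Z_n$ the partition function on $I$,
\begin{equation}\label{Pl}
\PP_0(l)=\frac{n!\,Q'_N\,e^{-N\beta|l|\int Vd\mu/2}}{N!\,\prod_s l_s!\ Z_n}\int_{\prod_s I_s^{l_s}}\Delta(x)^\beta\,e^{L'_N(h^x)}\prod_ie^{n\beta v(x_i)/2-\beta|l|U(x_i)}\,dx .
\end{equation}
The functions $x\mapsto L'_N(h^x)$ are bounded and equicontinuous, so the integral concentrates where each $x_i$ is at its point $s$. Let $h^l$ be the corresponding value of $h^x$. Then
\begin{multline}\label{Pl2}
\PP_0(l)\sim\frac{n^{|l|}Q'_N}{Z_n}\exp\Big\{L'_N(h^l)-\frac{N\beta|l|}2\int Vd\mu-\beta|l|\sum_sl_sU(s)\Big\}\\
\times\prod_{s<s'}|s-s'|^{\beta l_sl_{s'}}\prod_s\frac1{l_s!}\int_{I_s^{l_s}}\Delta(x)^\beta\prod_ie^{n\beta v(x_i)/2}\,dx .
\end{multline}
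Here $L'_N(h^l)$ is given by \eqref{lap}, and $Q'_N/Q'_n$ by \eqref{ratio}. The factor $Q_n'/Z_n$ does not depend on $l$ and is fixed by normalization.

The factors exponential in $n$ cancel, because $2\mathcal E_V+\int Vd\mu=v_*$. Rescaling $x_i-s$ by $n^{-1/2\nu_s}$ gives
\[
\frac{\PP_0(l)}{\PP_0(0)}\asymp\prod_sn^{e_s(l_s)},\qquad e_s(k)=\Big(1-\frac\beta2\Big)k-\frac{k+\beta k(k-1)/2}{2\nu_s}.
\]
By Theorem \ref{t2}(ii), $\E l_s=O(1)$, so $l$ is tight. Its law therefore concentrates on the maximizers of the $e_s$, and each of them has probability bounded below. Since $e_s(k+1)-e_s(k)=\beta(\xi_s-k)/2\nu_s$, these are the values stated in the theorem.

Given $l$, the Laplace transform of $\N[f]-n\int fd\mu$ is
\[
\exp\Big\{\sum_sl_sf(s)-|l|\int fd\mu+L'_N(f+h^l)-L'_N(h^l)\Big\}+o(1).
\]
By \eqref{id1} and \eqref{id3}, $\langle h^l,f\rangle/\beta=|l|\int fd\mu-\sum_sl_s\hat f(s)$. Substituting this in \eqref{lap} completes the proof. $\square$

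\medskip\noindent\textbf{Proof of Theorem \ref{t2}(iii).} Let $\mu$ be the semicircle law, so that $2U+1<\la^2/2$ for $|\la|>2$. Choose a smooth $V$ equal to $\la^2/2$ near $[-2,2]$ and near infinity, with $V=2U+1$ on $[3,4]$ and $V>2U+1$ elsewhere off $[-2,2]$. Its equilibrium measure is $\mu$, and $\sigma_*=[-2,2]\cup[3,4]$.

Let $l$ be the number of eigenvalues in the component of $I$ containing $[3,4]$. Formula \eqref{Pl} still holds. For $l\le\log n$ we have $L'_N(h^x)=O(l^2)$, by Theorem \ref{t2}(ii) and Lemma \ref{l2}(a). Applying \eqref{ratio} $l$ times gives $Q'_N/Q'_n=n^{-\beta l/2}e^{-n\beta l\mathcal E_V+O(l^2)}$. The integral of $\Delta^\beta\prod e^{n\beta(v(x_i)-v_*)/2}$ is $e^{O(l^2)}$; for the lower bound use Jensen's inequality on $[3,4]^l$. Thus
\[
\log\big(\PP_0(l)/\PP_0(0)\big)=(1-\beta/2)\,l\log n+O(l^2),\qquad l\le\log n .
\]
Compare with $l=\lfloor c_1\log n\rfloor$, where $c_1$ is small. If $c$ is much smaller than $c_1$, we get $\PP_0(l\le c\log n)\to0$. Now take $f\ge0$ equal to $1$ near $[3,4]$ and to $0$ on $[-2,2]$. $\square$

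\section{Appendix: proof of Proposition \ref{p1}}\label{s5}

Let $w=e^{-n\beta V/2}$, and let $P$ be a real polynomial of degree at most $n$. Let $x_0$ maximize $w|P|^\beta$ on $I$. By the H\"older condition, $w$ varies by at most a factor $2$ on a subinterval of $I$ of length $n^{-C_1}$ containing $x_0$. There $|P|\le2^{1/\beta}|P(x_0)|$. By Markov's inequality for polynomials, $|P|\ge|P(x_0)|/2$ on a subinterval of length $cn^{-C_1-2}$. Hence
\[
\max_Iwe^h|P|^\beta\le n^C\int_Iwe^h|P|^\beta .
\]
This proves the bound for conditional densities. So the first marginal densities for $n$ and for $n-1$ eigenvalues, with the weight $we^h$, are at most $n^C$.

Let $\E'$ refer to the system of $n-1$ eigenvalues, and put $P(x)=\prod_{i<n}(x-\la_i)$. Consider the two mean potentials $\tilde U=\E'\log|P|$ and $U_n=W+nU$. Take $\eta=n^{-C_2}$ so small that each of them changes by at most $1$ between $x\in\R$ and $x+i\eta$. By Jensen's inequality and Lemma \ref{l2}(b), for $x\in I$ and $t=1,2$,
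\begin{equation}\label{mom}
t\beta\tilde U(x)\le\log\E'|P(x)|^{t\beta}\le\log\E'|P(x+i\eta)|^{t\beta}\le t\beta\tilde U(x)+C\log n .
\end{equation}
Given $\la_n=x$, the other eigenvalues have the density $|P(x)|^\beta/\E'|P(x)|^\beta$ with respect to $\PP'$. By \eqref{mom}, its second moment is at most $n^C$. Apply \eqref{ent} to $f=\log|x'+i\eta-\cdot|$ and average over $x$. This gives $U_n=\tilde U+O(\log n)$ on $I$.

Since $p(x)$ is proportional to $w(x)e^{h(x)}\E'|P(x)|^\beta$, there is a constant $c_n$ such that
\begin{equation}\label{logp}
\log p=\beta W-c_n-n\beta(v_*-v)/2+O(\log n)\quad\text{on }I .
\end{equation}
On $\sigma$ we have $v=v_*$ and $p\le n^C$, so $\beta W\le c_n+C\log n$ there. The function $W$ is continuous on $\overline{\mathbb C}$ and subharmonic off $\sigma$. Hence this bound holds everywhere.

On the compact set $E=\{p\ge1/n\}$, \eqref{logp} gives $\beta W\ge c_n-C\log n$. The measure $np\mathbf 1_{I\setminus E}\,d\la$ has density at most $1$. So its potential, minus $U$ times its mass, is uniformly bounded on $\overline{\mathbb C}$. Subtracting this function from $W$ leaves a continuous function which is superharmonic off $E$. Hence $\beta W\ge c_n-C\log n$ everywhere.

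Finally, $W(\infty)=0$ gives $c_n=O(\log n)$. With \eqref{logp}, this proves \eqref{apriori}. $\square$

\section{Appendix: proof of Lemma \ref{l5}}\label{s6}

We compare local conditional measures, following the idea of Bourgade, Erd\H os and Yau \cite{BEY}. The concentration step is the argument of Maurey \cite{Ma}. Closely related averaged universality results follow from \cite{LS,EHL}, but we do not use them.

Order the eigenvalues and write $n$ for $n+1$, so that the law is $\PP_h$ with a fixed smooth $h$. Up to $o(1)$, the integral in the lemma is $n^{-1}\E_h\sum_{\la_i\in B}O_i$, where
\[
O_i=\min\Big\{M,\prod_{0<|j-i|\le J}\Big(1+\frac{R^2}{n^2\rho(\la_i)^2(\la_j-\la_i)^2}\Big)^{\beta/2}\Big\}.
\]
This is a bounded Lipschitz function of the logarithms of $2J$ rescaled gaps. In particular, it is insensitive to a change of scale by a factor $1+o(1)$.

Let $f$ be the primitive of the uniform probability density on an interval of length $\asymp1/n$, cut off outside $I$. Its bias is $O(\log^2n)$, by \eqref{apriori} and \eqref{bias}. By Lemma \ref{l2}(a) and (d) with $T=2$, we have $\Lambda(f/4)\le C\log n$. Put $\epsilon=1/100$, and apply Chebyshev's inequality to $O(n)$ such functions. Using also the bound for conditional densities, we find that with probability at least $1-n^{-5}$,
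\begin{equation}\label{rigid}
\sup_x\big|\#\{\la_i\le x\}-n\mu((-\infty,x])\big|\le n^\epsilon,\qquad\min_i(\la_{i+1}-\la_i)\ge n^{-C}.
\end{equation}

Let $K=\lfloor n^{1/4}\rfloor$. Up to $O(K)$ exceptions, the indices with $\la_i\in B$ can be divided into deterministic blocks $k+1,\dots,k+K$. It suffices to show that $\E\sum O_i$ is the same, up to a uniform $o(K)$, for any two such blocks, possibly from different models.

Condition on the eigenvalues outside a block. Call them \emph{good} if the conditional probability of \eqref{rigid} is at least $1-1/n$. They are good with probability at least $1-n^{-4}$. Map $[\la_k,\la_{k+K+1}]$ affinely onto $[0,K+1]$. The conditional density is then proportional to $\Delta(x)^\beta\prod e^{-\Phi(x_i)}$ on $0<x_1<\dots<x_K<K+1$. For good data $\Phi$ is convex, because $\Phi''\ge\beta(K+1)^{-2}-C/n$.

Let $\tilde\rho$ be the rescaled density of $n\mu$, and let $y_j$ be the rescaled outside eigenvalues. The equilibrium condition gives
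\[
\beta^{-1}\Phi'(x)=\mathrm{p.v.}\!\int\frac{\tilde\rho(t)\,dt}{x-t}-\sum_j\frac1{x-y_j}+O(n^{-1}).
\]
On the block, $\tilde\rho=1+O(n^\epsilon/K)$ and $\tilde\rho'=O(1/n)$. So the block contributes $\log(x/(K+1-x))$, with an error $O(n^\epsilon)$ in $L^1(0,K+1)$. The two boundary eigenvalues contribute a term that is the same for all blocks.

Consider next the part of $\tilde\rho\,dt-\sum\delta_{y_j}$ at distance more than $1$ from the block. By \eqref{rigid} and integration by parts, it contributes $O(n^\epsilon/(1+\min\{x,K+1-x\}))$. The rest consists of a bounded density and $O(n^\epsilon)$ points at distance at least $n^{-C}$ from the block. It contributes $O(n^\epsilon\log n)$ in $L^1$.

Thus two good conditional laws $\PP^1,\PP^2$ satisfy $\|\Phi_1'-\Phi_2'\|_{L^1}\le n^{2\epsilon}$. Under each of them the mean counting function is $x+O(n^\epsilon)$. The sum of their two relative entropies is therefore
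\[
(\E^2-\E^1)\sum_i(\Phi_1-\Phi_2)(x_i)\le n^{4\epsilon}.
\]

Let $O(x)$ be the sum of the $O_i$ over the indices at distance more than $J$ from the ends of the block, with the gaps measured in the variables $x$. This differs from $\sum O_i$ by $o(K)$. For two configurations $x,x'$, let $s_i$ be the logarithm of the ratio of their $i$-th gaps. Then $|O(x)-O(x')|\le C\sum\min\{1,|s_i|\}$. If $\mathcal H$ is minus the logarithm of the density of $\PP^1$, convexity gives
\[
\mathcal H(x)+\mathcal H(x')-2\mathcal H\Big(\frac{x+x'}2\Big)\ge2\beta\sum_i\log\cosh\frac{s_i}2 .
\]
For small $t>0$, we have $Ct\min\{1,|s|\}-2\beta\log\cosh(s/2)\le C't^2$. The Pr\'ekopa--Leindler inequality then yields $\E^1e^{tO}\,\E^1e^{-tO}\le e^{C't^2K}$. By the entropy inequality with $t=K^{-1/2}$,
\[
|\E^2O-\E^1O|\le n^{4\epsilon}/t+C'tK=o(K).
\]
Averaging over the outside eigenvalues completes the proof. $\square$

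\end{document}
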